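\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ran}{Ran}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[Necessary conditions for Sobolev regularity]{Necessary conditions for the
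Sobolev regularity of the Bergman and Szeg\H o projections in $\bbC^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a smooth bounded pseudoconvex domain in $\bbC^2$. We show that the
irregularity found by Barrett on worm domains occurs whenever $b\Omega$ contains a
complex curve $X$ on which the D'Angelo form is not exact. The Bergman projection is
then unbounded on $W^s(\Omega)$ for $s\ge\nu(X)$, where $\nu(X)$ is a finite number
determined by $X$ and the periods of the form. Nothing is assumed about the rest of
the boundary. This gives the converse of a theorem of Boas and Straube.

Next we prove that the Bergman projection is bounded on all Sobolev spaces if and only
if the Diederich--Forn\ae ss index equals one, provided that the points of infinite
type form a smoothly rectifiable set of finite area, or lie on a foliation tangent to
the complex structure, or that $\Omega$ is a Hartogs domain.

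The necessary conditions also hold for the Szeg\H o projection of suitable boundary
measures, among them the surface measure of the smooth worm.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Throughout, $\Omega\subset\bbC^2$ is a bounded pseudoconvex domain with $C^\infty$
boundary $M=b\Omega$, and $P$ is its Bergman projection. One calls $P$ \emph{exactly
regular} if it is bounded on the $L^2$ Sobolev space $W^s(\Omega)$ for every $s\ge0$.
This is equivalent to the same property of the $\pb$-Neumann operator on $(0,1)$-forms
\cite{BS90}. Our aim is to find geometric conditions that are \emph{necessary} for it.

Sufficient conditions are well developed; see \cite{St}. Boas and Straube \cite{BS93}
proved exact regularity when the points of infinite type lie in a complex curve
$X\subset M$ on which the D'Angelo form $\alpha$ is exact. They treated Hartogs domains
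in \cite{BS92}, and Straube and Sucheston \cite{SS} studied Levi-flat pieces. A second
line of work concerns the Diederich--Forn\ae ss index $\eta(\Omega)$, the supremum of
the $\eta\in(0,1)$ for which $-(-\rho)^\eta$ is plurisubharmonic near $M$ for some
defining function $\rho$. After Kohn \cite{Ko99} and Berndtsson and Charpentier
\cite{BC}, Liu and Straube \cite{LSt} showed that in $\bbC^2$ the condition
$\eta(\Omega)=1$ implies exact regularity.

Irregularity has been understood through examples. The worm $\Omega_\beta$ of Diederich
and Forn\ae ss \cite{DF} has in its boundary the annulus
$\{z_1=0,\ |\log|z_2|^2|<\beta-\frac\pi2\}$. Barrett \cite{Ba92} proved that its Bergman
projection is unbounded on $W^s$ for $s\ge\pi/(2\beta-\pi)$, and Christ \cite{Ch} that
it does not preserve $C^\infty(\overline{\Omega_\beta})$. Barrett's method is to dilate
the domain to a model on which the kernel can be analyzed. The method was extended to
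models fibered over other Riemann surfaces in \cite{Ba98}, and to higher dimensional
worms in \cite{BaS}. For the Szeg\H o projection, Monguzzi and Peloso \cite{MP} found
the sharp Lebesgue and Sobolev ranges on the distinguished boundary of the model worm,
with the smooth worm as their goal. Lanzani and Stein \cite{LaS} announced $L^p$
irregularity on smooth worms.

These results suggest that winding along a boundary curve is always an obstruction, and
that the sufficient conditions above are close to necessary. As far as we know, neither
statement has been proved for general domains. The difficulty is that a complex curve
in $M$ may sit inside a very irregular set of weakly pseudoconvex points. Then no model
domain is available, and the surrounding set could conceivably cancel the effect of the
curve. We show that it cannot.

\medskip

Let $X\subset M$ be a connected complex curve, that is, a locally closed complex
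submanifold of dimension one. The form $\alpha$, recalled in Section \ref{s:red}, is
closed on $X$, and its periods do not depend on the defining function. Let $\nu(X)$ be
the supremum of the $s\ge0$ for which the universal cover of $X$ carries a positive
harmonic function that each deck transformation $\gamma$ multiplies by
$\exp(s\int_\gamma\alpha)$. By Harnack's inequality, $\nu(X)<\infty$ if and only if
$\alpha$ is not exact on $X$. For an annulus $\{1<|w|<R\}$ with period $\varpi$ one has
$\nu(X)=2\pi^2/(|\varpi|\log R)$. On the worm this is Barrett's number
$\pi/(2\beta-\pi)$.

\begin{theorem}\label{t:1}
Let $X\subset b\Omega$ be a connected complex curve. If $P$ is bounded on $W^s(\Omega)$,
$s>0$, then $s<\nu(X)$. In particular, if $P$ is exactly regular, then $\alpha$ is exact
on every complex curve in $b\Omega$.
\end{theorem}

Let $K\subset M$ be the set of weakly pseudoconvex points, $K_\infty\subset K$ the set
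of points of infinite type, and $\cH^2$ the two-dimensional Hausdorff measure.

\begin{theorem}\label{t:2}
Assume one of the following.
\begin{itemize}
\item[(a)] $\cH^2(K_\infty)<\infty$, and up to an $\cH^2$-null set $K_\infty$ is covered
by countably many smooth real surfaces in $M$.
\item[(b)] A neighborhood of $K_\infty$ in $M$ has a smooth foliation by real surfaces
whose tangent planes at the points of $K_\infty$ are the complex tangent lines of $M$.
\item[(c)] $\Omega$ is invariant under the rotations of $z_2$.
\end{itemize}
Then $P$ is exactly regular if and only if $\eta(\Omega)=1$. In case {\rm(a)}, if
$\eta=\eta(\Omega)<1$, then $P$ is unbounded on $W^s(\Omega)$ for all
$s\ge\eta/(1-\eta)$. In case {\rm(c)}, and also when $K_\infty$ lies in a complex curve
contained in $M$, exact regularity is equivalent to the exactness of $\alpha$ on every
complex curve in $M$.
\end{theorem}

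The implication from $\eta(\Omega)=1$ to exact regularity is the theorem of Liu and
Straube; the converse is what we prove. Case (a) includes every subanalytic set
$K_\infty$ of dimension at most two. Case (b) includes Levi-flat pieces of $M$ whose
foliation extends to a neighborhood. On the worm $\eta=\pi/(2\beta)$ by \cite{Li}, so
that $\eta/(1-\eta)$ is again Barrett's number.

The Szeg\H o projection depends on a measure. Write $\rho_j=\p\rho/\p z_j$, let
$L=\rho_2\p_{z_1}-\rho_1\p_{z_2}$, and let $dm=d\sigma/|\p\rho|$, where $d\sigma$ is
surface measure.

\begin{theorem}\label{t:3}
Let $F\in C^\infty(M,\bbC)$ satisfy $\bar LF=\frac12\alpha(\bar L)$ on $K$, and let $S$
be the Szeg\H o projection for the measure $|e^F|^2dm$. If $S$ is bounded on $W^s(M)$,
$s>0$, then $s<\nu(X)$ for every connected complex curve $X\subset M$, and in case
{\rm(a)} also $s/(1+s)<\eta(\Omega)$. If $S$ is bounded on every $W^s(M)$ and one of
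{\rm(a)--(c)} holds, then $\eta(\Omega)=1$.

The surface measure is of this form whenever $\rho_2=0$ on $K$ and $\rho_1$ has a smooth
logarithm near $K$, as happens on the smooth worm.
\end{theorem}

Instead of dilating the domain, we concentrate the data on a real surface in $M$. In the
limit, the matrix coefficients of the Green operator become integrals of a
\emph{nonnegative} quantity over the paths of a Brownian motion that moves in the complex
tangent directions and is stopped on leaving $K$. We may therefore discard all the paths
that we do not understand. The reduction to the boundary and the microlocalization follow
Kohn \cite{Ko86} and Christ \cite{Ch}. The comparison with Schr\"odinger operators is in
the spirit of Christ and Fu \cite{CF}. Brownian motion along leaves goes back to Garnett
\cite{Ga}, and Adachi \cite{Ad} related it to the Diederich--Forn\ae ss exponent of
Levi-flat boundaries.

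Section \ref{s:red} reduces both projections to one boundary operator. Section
\ref{s:diff} introduces the diffusion and states the key estimate, Theorem \ref{t:key}.
The main results are derived from it in Sections \ref{s:irr} and \ref{s:index}, and its
proof is postponed to Section \ref{s:key}.

\section{Reduction to the boundary}\label{s:red}

\subsection{Notation}
Write $L=X_1+iX_2$ with $X_j$ real, and set
$$
Z=|\p\rho|^{-2}\sum_j\bar\rho_j\,\p_{z_j},\qquad T=i(Z-\bar Z),\qquad
\vt=-i\,\p\rho|_M,\qquad \lambda=\p\pb\rho(L,\bar L)\ge0 .
$$
Then $\vt(T)=1$, the fields $X_1,X_2$ span $H=\ker\vt$, and $K=\{\lambda=0\}$. The set
$K_\infty$ is where $\lambda$ vanishes together with all its iterated derivatives along
$X_1,X_2$. The \emph{D'Angelo form} is the real one-form on $M$ with
$$
\alpha(T)=0,\qquad \alpha(\bar L)=\p\pb\rho(Z,\bar L).
$$
We put $\alpha_j=\alpha(X_j)$ and $\omega=\alpha(L)$. Replacing $\rho$ by $e^h\rho$
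multiplies $L$ by $e^h$ and adds $dh$ to $\alpha|_H$.

The field $L$ annihilates $\rho$ and is divergence free in $\bbC^2$, so $X_1$ and $X_2$
preserve $m$. Inner products and adjoints on $M$ refer to $m$, and $\|\cdot\|_s$ is the
norm of $W^s(M)$.

The $(1,0)$-part of $[L,\bar L]$ is $-(\bar L\rho_2)\p_{z_1}+(\bar L\rho_1)\p_{z_2}$.
Pairing it with $\p\rho$ and with $(dz_1\wedge dz_2)(Z,\cdot)$ gives the first of the
identities
\begin{equation}\label{e:str}
[L,\bar L]=-i\lambda T-\bar\omega L+\omega\bar L,\qquad
\iota_{X_j}d\vt=\alpha_j\vt+\lambda\beta_j .
\end{equation}
The second, in which the $\beta_j$ are smooth one-forms, follows from $d\vt=i\p\pb\rho$.
The characteristic set of $L$ consists of $\Gamma^\pm=\{\pm\tau\vt:\tau>0\}$. A CR
distribution on $M$ extends holomorphically to $\Omega$, so its wave front set lies in
$\Gamma^+$.

\subsection{The boundary operator}
We treat $P$ and the projection $S$ of Theorem \ref{t:3} together.

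\begin{lem}\label{l:D}
There is an invertible classical elliptic pseudodifferential operator $A$ on $M$, of
order $-\frac12$ for $P$ and of order $0$ for $S$, with the following properties. Let
$D=A\bar LA^{-1}$, and let $\Pi$ be the orthogonal projection of $L^2(M)$ onto $\ker D$.
\begin{itemize}
\item[(i)] If $P$ {\rm(}or $S${\rm)} is bounded on $W^s$, $s\ge0$, then $\Pi$ is bounded
on $W^s(M)$.
\item[(ii)] $D-(\bar L-\frac12\bar\omega)$ has order zero, and its principal symbol
vanishes at the points of $\Gamma^+$ over $K$.
\end{itemize}
\end{lem}

\begin{proof}
For $S$ take $A=e^F$. For $P$, let $E$ be the Poisson operator of $\Omega$. Then $E^*E$
is a positive invertible pseudodifferential operator of order $-1$ with principal symbol
$|\p\rho|/(2|\xi|)$; see \cite{BdM}. Take $A=(E^*E)^{1/2}$. The map $U=EA^{-1}$ is
unitary from $L^2(M)$ onto the harmonic functions in $L^2(\Omega)$. It is an isomorphism
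of the corresponding $W^s$ spaces, and it carries $\ker D$ onto the Bergman space. So
$\Pi=U^{-1}PU$, which gives (i).

The principal symbol $a$ of $A$ equals $(2\tau)^{-1/2}$ at $\tau\vt$. The principal
symbol of $D-\bar L=-[\bar L,A]A^{-1}$ is the derivative of $-\log a$ along the cotangent
lift of $\bar L$. By \eqref{e:str}, over $K$ the lift of $X_j$ is tangent to $\Gamma^+$
and sends $\log\tau$ to $-\alpha_j$. This gives (ii).
\end{proof}

We give $D$ and $D^*$ their maximal domains; by Friedrichs' lemma, $C^\infty(M)$ is a
core for both. We use the Sobolev solvability of $\pb_b$ \cite{BSh,Ko86,KN} in the
following form.

\smallskip
\noindent(K) \emph{Let $k\ge0$. If $g\in W^k(M)$ and $\int g\vp\,dm=0$ for all smooth CR
functions $\vp$, then $g=\bar Lf$ with $\|f\|_k\le C_k\|g\|_k$.}
\smallskip

If $g\in W^1(M)$, the same estimate holds for $-\frac12\le k<0$. Indeed, $g$ then
annihilates all CR functions in $L^2$, by (K) with $k=1$. Given a smooth $\vp$, use (K)
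to solve $\bar L\vp'=\bar L\vp$ with $\|\vp'\|_{-k}\le C\|\bar L\vp\|_{-k}$. Then
$|\int g\vp\,dm|=|\int g\vp'\,dm|\le C\|g\|_k\|\bar L\vp\|_{-k}$, and the Hahn--Banach
theorem provides $f$.

\begin{lem}\label{l:G}
The range of $D$ is closed, so that $DD^*$ has a bounded inverse $G$ on $\Ran D$. If
$\Pi$ is bounded on $W^s(M)$, $s\ge0$, then
$$
|\la Gg,g'\ra|\le C\|g\|_s\|g'\|_{-s},\qquad g\in\Ran D\cap W^{s+2}(M),\quad g'\in\Ran D .
$$
\end{lem}

\begin{proof}
Applying (K) to $A^{-1}g$, we can solve $Df=g$ with $\|f\|_s\le C\|g\|_s$. For $s=0$ and
$g=Du$ with $u$ smooth, this bounds the distance from $u$ to $\ker D$ by $C\|Du\|$. So
the range is closed.

Let $u=Gg$. Then $D^*u=(I-\Pi)f$, and hence $\|D^*u\|_s\le C\|g\|_s$. Since
$D^*=-(A^*)^{-1}LA^*$, the complex conjugate of (K) gives $u'$ with $D^*u'=D^*u$ and
$\|u'\|_s\le C\|g\|_s$. Finally, $u-u'$ is orthogonal to $\Ran D$, so
$\la u,g'\ra=\la u',g'\ra$.
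\end{proof}

\section{A horizontal diffusion}\label{s:diff}

Let $(B^1,B^2)$ be a planar Brownian motion, and consider the Stratonovich equations
$$
d\Psi_r=\sqrt2\sum_jX_j(\Psi_r)\circ dB^j_r-\sum_j(\alpha_jX_j)(\Psi_r)\,dr,\qquad
\log J_r=\int_0^r\alpha(\circ\,d\Psi).
$$
We use a version of $(\Psi_r,J_r)$ that is smooth in the starting point $p\in M$, with
derivatives continuous in $r$; see \cite{Ku}. For every real $s$ we have
$\bbE_pJ_r^s\le e^{C_sr}$. The semigroup $\vp\mapsto\bbE_p[J^s_r\vp(\Psi_r)]$ has
generator
$$
\cA_s=\sum_j\big(X_j+(s-1)\alpha_j\big)(X_j+s\alpha_j).
$$
By \eqref{e:str}, a real function $\vp$ on $\bbC^2$ satisfies
\begin{equation}\label{e:A0}
\cA_0\vp=\p\pb\vp(L,\bar L)-\lambda\Re Z\vp .
\end{equation}
Let $\theta$ be the first exit time of $\Psi$ from $K$. For $r>0$ the event
$\{\theta\ge r\}$ is the event $\Psi[0,r]\subset K$. We set
$$
u^s_r(p)=\bbE_p[J_r^s;\ \theta\ge r].
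$$
We often use that stochastic integrals are local: if a continuous semimartingale vanishes
on a time interval, on some event, then so do the increments of its Stratonovich
integrals, almost surely on that event.

\begin{lem}\label{l:path}
Let $r>0$. Almost surely on $\{\theta\ge r\}$, we have $\Psi[0,r]\subset K_\infty$, and
$\Psi_r^*\vt=J_r\vt$ at $p$. Moreover, $\bbP_p(\theta\ge r)\le Ce^{-cr}$, with $c>0$
independent of $p$.
\end{lem}

\begin{proof}
If a smooth function $\vp$ vanishes along the path, then so does the quadratic variation
of $\vp(\Psi)$, and therefore $X_1\vp$ and $X_2\vp$ vanish along the path. Starting from
$\lambda$ we obtain the first claim. By \eqref{e:str}, the Stratonovich differential of
$J_r^{-1}\Psi_r^*\vt$ contains the factor $\lambda(\Psi_r)$, which gives the second.

By \eqref{e:A0}, $\cA_0|z|^2=|\p\rho|^2>0$ on $K$. Hence $\bbE_p\theta$ is bounded, and
the Markov property gives the exponential decay.
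\end{proof}

Fix a small $\eps_0>0$. Stop the path each time it reaches distance $\eps_0$ from the
previous stopping point, and let $n_r$ be the number of stops up to time $r$. If $a$ is
large, the first stopping time $\theta_1$ satisfies $\bbE_pe^{-a\theta_1}\le\frac12$ for
all $p$. Hence
\begin{equation}\label{e:stops}
\bbP_p(n_r\ge n)\le e^{ar}2^{-n}.
\end{equation}

\begin{lem}\label{l:occ}
For every Borel function $\vp\ge0$ on $M$ and every $p\in M$,
$$
\bbE_p\int_0^1J_r^s\,\vp(\Psi_r)\,dr\le C_s\|\vp\|_{L^2(\cH^2)} .
$$
If $N\subset M$ is a smooth surface, then almost surely $\Psi$ spends a null set of times
in $\{q\in N:T_qN\ne H_q\}$.
\end{lem}

\begin{proof}
By Girsanov's theorem we may drop $J_r^s$ at the cost of a bounded additional drift. This
does not affect \eqref{e:stops}. On each ball of radius $\eps_0$ centered on $M$, one of
the functions $|Lz_j|$ is bounded below. Between two stops, $z_j(\Psi)$ is then a planar
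It\^o process with bounded coefficients and uniformly nondegenerate diffusion matrix.
Krylov's estimate \cite[Ch.~2]{Kr} bounds the expected integral of $g(z_j(\Psi))$ over
this time interval by $C\|g\|_{L^2(\bbC)}$. Take
$g(\zeta)^2=\sum_{z_j(q)=\zeta}\vp(q)^2$. Since $z_j$ is $1$-Lipschitz,
$\|g\|_{L^2(\bbC)}\le\|\vp\|_{L^2(\cH^2)}$. Now sum over the stops, using
\eqref{e:stops}.

For the second claim, let $t$ be a local defining function of $N$. By the occupation
times formula, the quadratic variation of $t(\Psi)$ does not charge the times at which
$t(\Psi)=0$.
\end{proof}

\begin{lem}\label{l:DF}
Let $s>0$. If $u^s_r<1$ on $M$ for some $r>0$, then $\eta(\Omega)>s/(1+s)$.
\end{lem}

\begin{proof}
We use the formula for the index due to Liu \cite{Li}, in the form given by Yum
\cite[Thm.~1.1]{Yu}. It implies that $\eta(\Omega)\ge s/(1+s)$ if some defining function
satisfies
$$
s|\omega|^2-\pb_b\alpha^{1,0}(L,\bar L)\le0\quad\text{on }K .
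$$
By \eqref{e:str}, the left side equals $\Re\bar L\omega+(s-1)|\omega|^2=s^{-1}\cA_s1$ on
$K$. Replacing $\rho$ by $e^h\rho$ turns $\cA_s1$ into $e^{(2-s)h}\cA_s(e^{sh})$. So it
suffices to find a smooth $f>0$ with $\cA_sf<0$ on $K$.

The smooth functions $f_{r,b}(p)=\bbE_p[J_r^s\exp(-b\int_0^r\lambda(\Psi))]$ decrease to
$u^s_r$ as $b\to\infty$. By compactness, $\max f_{r,b}<1$ for some $b$. Then
$f=\int_0^rf_{v,b}\,dv$ satisfies $(\cA_s-b\lambda)f=f_{r,b}-1<0$, as required. By
H\"older's inequality, $\max f_{r,b}<1$ persists when $s$ is slightly increased. This
makes the inequality strict.
\end{proof}

Call a compact set $C$ \emph{horizontal} if it lies in a smooth embedded surface
$N\subset M$, not necessarily connected, with $T_qN=H_q$ for all $q\in C$. For a Borel
function $\psi\ge0$ on $M$ put
$$
\cG_s\psi(p)=\bbE_p\int_0^\theta J_r^s\,\psi(\Psi_r)\,dr .
$$
The following estimate is the core of the paper.

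\begin{thm}\label{t:key}
Suppose that $\Pi$ is bounded on $W^s(M)$, $s>0$. There is a constant $c_s$ such that,
for every horizontal compact set $C$ and every continuous $\psi\ge0$ on $C$, extended by
zero,
$$
\|\cG_s\psi\|_{L^2(C,\cH^2)}\le c_s\|\psi\|_{L^2(C,\cH^2)} .
$$
\end{thm}

\section{Sobolev irregularity}\label{s:irr}

\begin{proof}[Proof of Theorem \ref{t:1}]
By Lemma \ref{l:D}, $\Pi$ is bounded on $W^s(M)$. The curve $X$ lies in $K$, and
$X_1,X_2$ are tangent to it. Hence $\cA_s$ restricts to an elliptic operator on $X$. If
locally $\alpha|_X=dh$, then $\cA_s=e^{-sh}\cA_0e^{sh}$ there. By \eqref{e:A0}, $\cA_0$ is
a positive multiple of the Laplacian of $X$. Thus $\nu(X)$ is the supremum of the $s$ for
which $\cA_sf=0$ has a positive solution on $X$.

Let $X'\Subset X$ be a smoothly bounded subdomain and $\theta'\le\theta$ the exit time
from $X'$. Let $\Lambda(s)$ be the principal Dirichlet eigenvalue of $-\cA_s$ on $X'$,
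with eigenfunction $\psi>0$. The set $\overline{X'}$ is horizontal, and on $X'$
$$
\cG_s\psi\ge\bbE\int_0^{\theta'}J_r^s\psi(\Psi_r)\,dr
=\psi\int_0^\infty e^{-\Lambda(s)r}\,dr .
$$
Theorem \ref{t:key} gives $\Lambda(s)\ge1/c_s$.

Since $\Lambda(s)=-\lim_{r\to\infty} r^{-1}\log\bbE_p[J_r^s;\theta'>r]$, the function
$\Lambda$ is concave, and $\Lambda(s+1)\ge-C_{s+1}$. So $\Lambda(s+\eps)>0$ for some
$\eps>0$ independent of $X'$. The solution of $\cA_{s+\eps}f=0$ on $X'$ with boundary
value $1$ is then positive. Normalize it at a fixed point and let $X'$ exhaust $X$. By
Harnack's inequality we obtain a positive solution on $X$. Therefore
$s+\eps\le\nu(X)$.
\end{proof}

\section{The Diederich--Forn\ae ss index}\label{s:index}

Let $\cC$ be an increasing union of horizontal compact sets. Let $\theta_\cC\le\theta$ be
the first time at which the path leaves $K$ or has spent positive time outside $\cC$. If
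$\Pi$ is bounded on $W^s(M)$, we claim that
\begin{equation}\label{e:master}
\int_1^\infty\bbE_p[J_r^s;\ \theta_\cC\ge r]\,dr\le C_s\,\cH^2(\cC)^{1/2},\qquad p\in M,
\end{equation}
with $C_s$ independent of $\cC$. Indeed, by Theorem \ref{t:key} and monotone convergence,
the function $\vp=1_\cC\,\cG_s1_\cC$ has norm at most $c_s\cH^2(\cC)^{1/2}$ in
$L^2(\cH^2)$. By the Markov property,
$$
\bbE_p\int_0^1J_v^s\vp(\Psi_v)\,dv\ \ge\
\bbE_p\int_0^11_\cC(\Psi_v)\int_v^\infty1_{\{\theta\ge r\}}J_r^s\,1_\cC(\Psi_r)\,dr\,dv .
$$
The right side dominates the left side of \eqref{e:master}, and Lemma \ref{l:occ}
proves the claim.

The Markov property also gives $u^s_r\le u^s_v\sup u^s_{r-v}$ for $0<v<r$. In particular,
\begin{equation}\label{e:avg}
u^s_r(p)\le C_s\int_{r-1}^ru^s_v(p)\,dv,\qquad r\ge2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:2}]
If $\eta(\Omega)=1$, then $P$ is exactly regular by \cite[Cor.~2]{LSt}. We prove the
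other implications.

\smallskip
\emph{Case} (a). Suppose that $P$ is bounded on $W^s$, $s>0$. Let $N_i$ be the covering
surfaces and $C_i=\{q\in K_\infty\cap N_i:T_qN_i=H_q\}$. Up to an $\cH^2$-null set,
$\bigcup C_i$ is a union $\cC$ of countably many disjoint compact sets, each contained in
one $C_i$. A finite union of these sets is horizontal. By Lemmas \ref{l:path} and
\ref{l:occ}, $\theta_\cC=\theta$ almost surely. So \eqref{e:master} shows that
$\int_1^\infty u^s_r\,dr$ is bounded on $M$.

By \eqref{e:avg}, the functions $u^s_r$ are uniformly bounded. Hence $u^s_r\le Cu^s_v$
for $1\le v\le r$, and so $u^s_r\le C/(r-1)$. Lemma \ref{l:DF} gives
$\eta(\Omega)>s/(1+s)$. Both assertions about this case follow.

\smallskip
\emph{Case} (b). Suppose that $P$ is exactly regular, and fix $s>0$. Cover $K_\infty$ by
finitely many foliation charts such that each plaque meets a bounded number of other
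plaques. Take $\eps_0$ so small that each $\eps_0$-ball centered on $K_\infty$ lies in one
chart. The transverse coordinate $t$ of a chart satisfies $X_jt=0$ on $K_\infty$. Hence,
until time $\theta$, the path stays in one plaque between consecutive stops.

Let $\cC$ be the part of $K_\infty$ in the plaques that can be reached from $p$ by a chain
of at most $n+1$ plaques. It lies in one leaf, so it is an increasing union of horizontal
compact sets, and $\cH^2(\cC)\le C^{n+1}$. On $\{\theta\ge v,\ n_v\le n\}$ we have
$\theta_\cC\ge v$.

Let $\eps>0$, $b\ge1$, $s'>s$, $r\ge2$ and $n=\lfloor br\rfloor$. For $r-1\le v\le r$,
cover the event $\{\theta\ge v\}$ by its intersections with
$$
\{J_v\le e^{\eps r}\},\qquad \{J_v>e^{\eps r},\ n_v\le n\},\qquad \{n_v>n\}.
$$
On the first set use Lemma \ref{l:path}. On the second use \eqref{e:master} with exponent
$s'$. On the third use the Cauchy--Schwarz inequality and \eqref{e:stops}. By
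\eqref{e:avg},
$$
u^s_r\le C_se^{(s\eps-c)r}+C_{s,s'}\,e^{-(s'-s)\eps r}C^{br}+C_se^{C_sr}2^{-br/2}.
$$
Choose $\eps$ small, then $b$ large, then $s'$ large. All three terms tend to zero as
$r\to\infty$. By Lemma \ref{l:DF}, $\eta(\Omega)>s/(1+s)$ for every $s$.

\smallskip
\emph{Curves and case} (c). In view of Theorem \ref{t:1}, it remains to show that
$\eta(\Omega)=1$ if $\alpha$ is exact on every complex curve in $M$. Fix $s>0$.

If $K_\infty$ lies in a complex curve on which $\alpha=dh$, then
$\log J_r=h(\Psi_r)-h(p)$ is bounded on $\{\theta\ge r\}$. Lemmas \ref{l:path} and
\ref{l:DF} conclude the proof.

In case (c), take $\rho$ invariant. Let $Y$ be the generator of the rotations, and let
$\mu=\vt(Y)=z_2\rho_2$. Since $d\mu=-\iota_Yd\vt$, \eqref{e:str} gives
$X_j\mu=\alpha_j\mu+\lambda\beta_j(Y)$. So
\begin{equation}\label{e:mu}
\mu(\Psi_r)=J_r\,\mu(p)\quad\text{on }\{\theta\ge r\}.
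\end{equation}
Where $\mu=0$ we have $Lz_1=\rho_2=0$; at points with $z_2=0$ this holds by symmetry.

Let $\mu(p)=0$. Until time $\theta$ the path then stays in the component of
$M\cap\{z_1=z_1(p)\}$ that contains $p$. If this component is a point or a circle, then
$\theta=0$ almost surely. Otherwise it is a closed disc or annulus. There $\alpha$ is
exact and rotation invariant, so it has a radial primitive, which is bounded independently
of $p$. Hence $u^s_r\le Ce^{-cr}$ on $\{\mu=0\}$.

Fix $r$ with $u^s_r<\frac12$ on $\{\mu=0\}$. As a decreasing limit of continuous
functions, $u^s_r$ is upper semicontinuous. So $u^s_r<\frac12$ on $\{|\mu|<\eps\}$ for
some $\eps>0$. On $\{|\mu|\ge\eps\}$, \eqref{e:mu} gives $u^s_v\le C_\eps e^{-cv}$ for all
$v$. Therefore
$$
\sup u^s_{nr}\le\max\big\{\tfrac12\sup u^s_{(n-1)r},\ C_\eps e^{-cnr}\big\},
$$
which forces $\sup u^s_{nr}\to0$. Lemma \ref{l:DF} applies again.
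\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}]
The proofs of the necessary conditions used only the boundedness of $\Pi$, so they apply
to $S$. If $\rho_2=0$ on $K$, then $\alpha(\bar L)=\bar L\rho_1/\rho_1$ and
$\bar L\log|\p\rho|=\bar L\log|\rho_1|$ on $K$. Take $\Re F=\frac12\log|\p\rho|$ on $M$,
and $\Im F=\frac12\arg\rho_1$ near $K$. Then $\bar LF=\frac12\alpha(\bar L)$ on $K$, and
$|e^F|^2dm=d\sigma$.
\end{proof}

\section{Proof of Theorem \ref{t:key}}\label{s:key}

\subsection{Test functions}
Let $N$ be the surface that contains $C$. We shrink it to a small relatively compact
neighborhood of $C$, transverse to $T$. The flow of $T$ gives coordinates $(w,t)$ near
$N$, with $w\in N$, $|t|<t_0$ and $T=\p_t$. We have $dt=\vt$ on $C$, so we may assume that
$dt$ is close to $\vt$ on $N$. Along $N$ we write $dm=d\mathsf a(w)\,dt$. The measure
$d\mathsf a$ is comparable to $\cH^2$, with constants independent of $N$.

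A \emph{profile} is a finite sum of functions $\Phi(w,y)=\psi(w)f(y)$ on $N\times\bbR$,
with $\psi\in C_c^\infty(N)$ and $\hat f\in C_c^\infty(0,\infty)$. Fix a cutoff
$\chi_0\in C_c^\infty(-t_0,t_0)$ equal to one near $0$, and set
$$
\Phi_\delta(w,t)=\delta^{-1/2}\,\Phi(w,t/\delta)\,\chi_0(t).
$$
As $\delta\to0$, these functions are bounded in $L^2$ and tend to zero in $L^1$. They
oscillate at frequency $1/\delta$ in the direction of $+dt$. So they are
$O(\delta^\infty)$ microlocally near $\Gamma^-$, and for $\Phi=\psi f$ and every real $k$,
\begin{equation}\label{e:norm}
\limsup_{\delta\to0}\delta^k\|\Phi_\delta\|_k\le
C_k\|\psi\|_{L^2(N)}\|\tau^k\hat f\|_{L^2},
\end{equation}
with $C_k$ independent of $N$.

If $w\in N$ and $\Psi_r(w)\in N$, let $J'_r=dt(d\Psi_r\,T)\in\bbR$. For two profiles
define
$$
k_{\Phi,\Phi'}(r)=\int_N\bbE_w\Big[J_r^{1/2}\int_\bbR\Phi(\Psi_r,J_r'y)\,
\overline{\Phi'(w,y)}\,dy\,;\ \theta\ge r,\ \Psi_r\in N\Big]\,d\mathsf a(w).
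$$

\begin{prop}\label{p:lim}
The function $k_{\Phi,\Phi'}$ is bounded, and for every $\kappa>0$
$$
\lim_{\delta\to0}\big\la(DD^*+\kappa)^{-1}\Phi_\delta,\Phi'_\delta\big\ra
=\int_0^\infty e^{-\kappa r}k_{\Phi,\Phi'}(r)\,dr .
$$
\end{prop}

\subsection{An energy identity}
Let $L_\alpha=L+\frac12\omega$ and
$$
\cE(v)=\sum_j\big\|(X_j+\tfrac12\alpha_j)v\big\|^2 .
$$
The operator associated with $\cE$ is $\cL=-\cA_{1/2}$. We have
$\|L_\alpha v\|^2+\|\bar L_\alpha v\|^2=2\cE(v)$. By \eqref{e:str},
$$
L_\alpha^*L_\alpha-\bar L_\alpha^*\bar L_\alpha
=[L,\bar L]+\bar\omega L-\omega\bar L+\tfrac12(L\bar\omega-\bar L\omega)
=-i\lambda T+i\Im(L\bar\omega).
$$
Consequently,
\begin{equation}\label{e:energy}
\|L_\alpha v\|^2=\cE(v)+\tfrac12\Re\la\lambda T'v,v\ra,\qquad v\in W^1(M),
\end{equation}
where $T'=-i(T+\frac12\operatorname{div}_mT)$ is symmetric.

Fix a self-adjoint pseudodifferential operator $\chi$ of order zero, with microsupport in
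$\{\xi(T)>0\}$, whose principal symbol takes values in $[0,1]$ and equals one near
$\Gamma^+$. Call a family $u_\delta\in W^1(M)$ \emph{tame} if $u_\delta\to0$ weakly in
$L^2$ and $Lu_\delta$ is bounded in $L^2$. All limits below are taken as $\delta\to0$, and
we often omit the subscript.

\begin{lem}\label{l:micro}
Let $u$ be tame and $v=\chi u$.
\begin{itemize}
\item[(i)] If $B$ has order zero and its principal symbol vanishes on
$\Gamma^+\cup\Gamma^-$, then $\|Bu\|\to0$. If $\|\lambda u\|\to0$, it suffices that the
symbol vanish on the part of $\Gamma^+\cup\Gamma^-$ over $K$.
\item[(ii)] We have $\|v\|\le\|u\|+o(1)$, $\|D^*v\|\le\|D^*u\|+o(1)$ and
$\la\Phi_\delta,v-u\ra\to0$. If $\cE(u)$ is bounded, then $\cE(v)\le\cE(u)+o(1)$.
\item[(iii)] If $\|\lambda v\|\to0$, then $\|D^*v+L_\alpha v\|\to0$.
\end{itemize}
\end{lem}

\begin{proof}
Operators of negative order send weakly null families to strongly null ones. Let $b$ and
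$\ell$ be the principal symbols of $B$ and $L$. For every $\eps>0$ we have
$|b|^2\le\eps+C_\eps(|\ell|^2/|\xi|^2+\lambda^2)$, and under the first hypothesis the term
$\lambda^2$ can be omitted. By G\aa rding's inequality,
$$
\|Bu\|^2\le2\eps\|u\|^2+C_\eps\big(\|Lu\|_{-1}^2+\|\lambda u\|^2\big)+o(1),
$$
again without the term in $\lambda$ in the first case. This proves (i).

The essential norm of $\chi$ is one. Its commutators with $D^*$ and $X_j$ have principal
symbols that vanish near $\Gamma^\pm$. Also $\Phi_\delta$ is negligible near $\Gamma^-$,
and the symbol of $1-\chi$ vanishes near $\Gamma^+$. So (ii) follows from (i). Finally,
$v$ is tame and $\chi$ vanishes microlocally near $\Gamma^-$. Hence (iii) follows from (i)
and Lemma \ref{l:D}(ii).
\end{proof}

\subsection{Proof of Proposition \ref{p:lim}}
By polarization we may take $\Phi'=\Phi$. Write $k=k_{\Phi,\Phi}$ and
$$
I(\kappa)=\int_0^\infty e^{-\kappa r}k(r)\,dr,\qquad
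q_\delta=\la(DD^*+\kappa)^{-1}\Phi_\delta,\Phi_\delta\ra .
$$
Recall that
\begin{equation}\label{e:var}
q_\delta=\max_u\big\{2\Re\la\Phi_\delta,u\ra-\|D^*u\|^2-\kappa\|u\|^2\big\}.
\end{equation}
For a smooth potential $V\ge0$, the quantity
$q_\delta(V)=\la(\cL+V+\kappa)^{-1}\Phi_\delta,\Phi_\delta\ra$ has the same description,
with $\cE(u)+\la Vu,u\ra$ in place of $\|D^*u\|^2$. We shall squeeze $q_\delta$ between
two such quantities.

\smallskip
\emph{Step 1: two real operators with the same limit.} We show that
\begin{equation}\label{e:two}
\lim_{b\to\infty}\lim_{\delta\to0}q_\delta(b\lambda^2)
=\lim_{\delta\to0}q_\delta(\delta^{-3}\lambda^2)=I(\kappa).
\end{equation}
By the Feynman--Kac formula,
$$
\la e^{-r(\cL+V)}\Phi_\delta,\Phi_\delta\ra=\int_M\overline{\Phi_\delta(p)}\,
\bbE_p\Big[J_r^{1/2}e^{-\int_0^rV(\Psi)}\,\Phi_\delta(\Psi_r)\Big]\,dm(p).
$$
Substitute $p=(w,\delta y)$ and fix $w,y$. Almost surely, the path from $p$ is uniformly
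within $O(\delta)$ of the path from $w$. Moreover, $\delta^{1/2}\Phi_\delta(\Psi_r(p))$
tends to $\Phi(\Psi_r(w),J_r'y)$ if $\Psi_r(w)\in N$, and to zero otherwise.

For $V=b\lambda^2$, the exponential factor tends to its value on the path from $w$. As
$b\to\infty$, that value tends to the indicator of $\{\theta\ge r\}$.

For $V=\delta^{-3}\lambda^2$, the exponential factor tends to the same indicator. Indeed,
if the path from $w$ leaves $K$, then $\int V\to\infty$. If it stays in $K$, then
$\lambda=O(\delta^2)$ along the path from $p$, because $\lambda\ge0$ vanishes to second
order on $K$. So $V=O(\delta)$ along that path.

The profile is bounded and integrable, and $J_r^{1/2}$ has bounded second moments. Hence
in both cases the matrix coefficient tends to $k(r)$. The semigroups are contractions on
$L^2$, so $k$ is bounded, and \eqref{e:two} follows by dominated convergence in $r$.

\smallskip
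\emph{Step 2: upper bound.} The maximizer in \eqref{e:var} is
$(DD^*+\kappa)^{-1}\Phi_\delta$, which tends weakly to zero. Let $u$ be a smooth function
within $\delta$ of it in the graph norm of $D^*$. Then $u$ is tame. Let $v=\chi u$.

Choose a self-adjoint elliptic operator $\Theta$ of order $\frac12$ with $\Theta^2=T'$
microlocally on the microsupport of $\chi$. We have
$$
\tfrac12(\lambda\Theta^2+\Theta^2\lambda)
=\Theta\lambda\Theta+\tfrac12[[\lambda,\Theta],\Theta],
$$
and the double commutator has order $-1$. So \eqref{e:energy} becomes
$$
\|L_\alpha v\|^2=\cE(v)+\tfrac12\|\lambda^{1/2}\Theta v\|^2+o(1).
$$
The left side is bounded. Hence $\lambda\Theta v$ is bounded in $L^2$, so $\lambda v$ is
bounded in $W^{1/2}$, and $\|\lambda v\|\to0$. By Lemma \ref{l:micro}, for each fixed $b$,
$$
\|D^*u\|^2\ge\cE(v)+b\|\lambda v\|^2-o(1).
$$
Together with part (ii) of that lemma this gives $q_\delta\le q_\delta(b\lambda^2)+o(1)$.
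Thus $\limsup q_\delta\le I(\kappa)$.

\smallskip
\emph{Step 3: lower bound for large $\kappa$.} Let $V=\delta^{-3}\lambda^2$ and
$u=(\cL+V+\kappa)^{-1}\Phi_\delta$. Then $\|u\|$ and $\cE(u)$ are bounded, and
$\|\lambda u\|\le C\delta^{3/2}$. For large $\kappa$, the Feynman--Kac formula shows that
the resolvent is bounded on $L^\infty$ uniformly in $\delta$. As $\Phi_\delta\to0$ in
$L^1$, we get $u\to0$ weakly.

We claim that $\|u\|_1\le C/\delta$ if $\kappa$ is large, independently of $\delta$. Let
$Y$ run through a smooth frame of $TM$. Apply $Y$ to the equation for $u$ and pair with
$Yu$. The commutator $[\cL,Y]$ has the form $\sum_jX_jP_j+P_0$, with $P_j$ of first order.
Therefore
$$
|\la[\cL,Y]u,Yu\ra|\le\cE(Yu)+C\|u\|_1^2 .
$$
Since $\lambda\ge0$, we have $|Y\lambda|^2\le C\lambda$. Hence
$$
|\la(YV)u,Yu\ra|\le\la VYu,Yu\ra+C\delta^{-3}\|\lambda u\|\,\|u\|
\le\la VYu,Yu\ra+C\delta^{-3/2}.
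$$
Summing over $Y$, we obtain
$$
\kappa\|u\|_1^2\le C\big(\|u\|_1^2+\|\Phi_\delta\|_1\|u\|_1+\delta^{-3/2}\big),
$$
which proves the claim. The computation is justified by adding to $\cL$ a small positive
multiple of the Laplacian $d^*d$ and passing to the limit.

Thus $u$ is tame. Let $v=\chi u$; then $\|\lambda v\|\to0$. We have
$$
\la\lambda T'v,v\ra=\la\chi T'\chi u,\lambda u\ra+\la[\chi,\lambda]T'\chi u,u\ra .
$$
The first term is $O(\delta^{-1}\delta^{3/2})$. The second tends to zero by Lemma
\ref{l:micro}(i), because $[\chi,\lambda]T'\chi$ has order zero and its principal symbol
vanishes near $\Gamma^\pm$. By \eqref{e:energy} and Lemma \ref{l:micro},
$\|D^*v\|^2\le\cE(u)+o(1)$. Using $v$ in \eqref{e:var} we get
$q_\delta\ge q_\delta(V)-o(1)$. So $\liminf q_\delta\ge I(\kappa)$.

\smallskip
\emph{Step 4: all $\kappa$.} We have shown that $q_\delta\to I(\kappa)$ for large
$\kappa$. Both sides are holomorphic in $\Re\kappa>0$ and bounded by $C/\Re\kappa$. By
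Vitali's theorem the convergence holds for all $\kappa>0$. \qed

\subsection{End of the proof of Theorem \ref{t:key}}
We first move the test functions into the range of $D$. If $v\in W^{-s-2}(M)$ and
$D^*v=0$, then $\overline{A^*v}$ is a CR distribution. So the wave front set of $v$ lies
in $\Gamma^-$. By the closed graph theorem,
$|\la v,\Phi_\delta\ra|\le O(\delta^\infty)\|v\|_{-s-2}$ for all such $v$. The
Hahn--Banach theorem gives $e_\delta$ with $\|e_\delta\|_{s+2}=O(\delta^\infty)$ such that
$g_\delta=\Phi_\delta-e_\delta$ is orthogonal to $\ker D^*$. Thus $g_\delta\in\Ran D$.
Define $g'_\delta$ from $\Phi'$ in the same way.

On $\Ran D$ we have $\|(DD^*+\kappa)^{-1}-G\|\le\kappa\|G\|^2$. Let $\Phi=\psi f$ and
$\Phi'=\psi'f'$. Proposition \ref{p:lim}, Lemma \ref{l:G} and \eqref{e:norm} give
\begin{equation}\label{e:last}
\Big|\int_0^\infty e^{-\kappa r}k_{\Phi,\Phi'}(r)\,dr\Big|\le
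C\|\psi\|_{L^2(N)}\|\psi'\|_{L^2(N)}\|\tau^s\hat f\|\,\|\tau^{-s}\hat f'\|+O(\kappa),
\end{equation}
with $C$ independent of $N$ and of the profiles.

Now take $\psi,\psi',\hat f,\hat f'$ nonnegative. For $J'>0$,
$$
\int_\bbR f(J'y)\overline{f'(y)}\,dy
=\frac1{2\pi J'}\int_0^\infty\hat f(\tau/J')\,\hat f'(\tau)\,d\tau\ge0,
$$
and for $J'\le0$ the integral vanishes. So \emph{every path contributes a nonnegative
amount} to $k_{\Phi,\Phi'}$. We may let $\kappa\to0$ in \eqref{e:last} and keep only the
paths that start and end in $C$. For these paths $J'_r=J_r$, by Lemma \ref{l:path} and
because $dt=\vt$ on $C$.

Fix $\vp\in C_c^\infty(\bbR)$ with $\vp\ge0$ and $\int\vp^2=1$. Let
$\vp_R=R^{-1/2}\vp(\cdot/R)$, and choose
$$
\hat f(\tau)=\tau^{-s-1/2}\vp_R(\log\tau),\qquad
\hat f'(\tau)=\tau^{s-1/2}\vp_R(\log\tau).
$$
Then $\|\tau^s\hat f\|=\|\tau^{-s}\hat f'\|=1$, and as $R\to\infty$,
$$
J^{1/2}\int_\bbR f(Jy)\overline{f'(y)}\,dy
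=\frac{J^s}{2\pi}\int_\bbR\vp_R(x-\log J)\,\vp_R(x)\,dx\longrightarrow\frac{J^s}{2\pi}.
$$
By Fatou's lemma,
$$
\int_C\psi'\,\cG_s(1_C\psi)\,d\mathsf a\le C\|\psi\|_{L^2(N)}\|\psi'\|_{L^2(N)} .
$$
A continuous nonnegative function on $C$ is the uniform limit on $C$ of nonnegative
functions in $C_c^\infty(N)$ whose $L^2(N)$ norms tend to its $L^2(C)$ norm. So the
inequality holds for all continuous $\psi,\psi'\ge0$ on $C$, with the norms taken over
$C$. Duality completes the proof. \qed

\section*{Final Remarks}

Our results concern estimates without loss of derivatives. They do not show that $P$ fails
to preserve $C^\infty(\overline\Omega)$, which on the worm is the theorem of Christ
\cite{Ch}. Nor do we claim that $P$ is bounded for all $s$ below the thresholds in
Theorems \ref{t:1} and \ref{t:2}.

Theorem \ref{t:key} holds on every domain, but it sees only the paths that begin and end
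on a fixed surface. In an arbitrary set $K$, a path can wind around small holes and be
displaced in the direction of $T$ by an amount whose distribution has no atoms. This is
the Aharonov--Bohm effect studied in \cite{CF}, and it is the reason why we need a
hypothesis in Theorem \ref{t:2}.

For a general boundary measure, the Szeg\H o projection leads to the same diffusion with
an additional magnetic phase. The assumption on $F$ in Theorem \ref{t:3} removes this
phase. When $K$ lies in a complex curve in $M$, measures satisfying it always exist, since
$\pb$ is solvable on open Riemann surfaces. We do not know whether the conclusions of
Theorem \ref{t:3} hold for every smooth positive measure.

\end{document}
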